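\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\oD}{\overline{D}}
\newcommand{\pD}{\partial D}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[H\"older continuous proper holomorphic maps]{H\"older continuous proper holomorphic maps in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the boundary regularity of proper holomorphic maps in the lowest positive codimension. For $n\geq2$, a proper holomorphic map from $\BB^{n}$ to $\BB^{n+1}$ is rational if it is $C^{2}$ up to the boundary, whereas Dor and Hakim constructed in 1990 non-rational ones that are continuous up to the boundary. H\"older continuous non-rational maps between balls have been available only in a large codimension. We construct them in codimension one. More precisely, there is $\alpha_{n}>0$, depending only on $n$, such that every smoothly bounded strictly pseudoconvex domain in $\CC^{n}$ admits proper holomorphic maps to $\BB^{n+1}$ whose H\"older exponent at every boundary point equals any prescribed $\alpha\in(0,\alpha_{n}]$. These maps satisfy an approximation theorem of Nash--Kuiper type. H\"older continuous proper maps also exist into every bounded $C^{2}$ domain of dimension greater than $n$.
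\end{abstract}

\maketitle

\section{Introduction and main results}

Let $D\subset\CC^{n}$, $n\geq2$, be a bounded domain and let $\BB^{N}$ be the unit ball of $\CC^{N}$. A classical problem of several complex variables is to describe the proper holomorphic maps $F:D\to\BB^{N}$. For a nonconstant holomorphic map which is continuous on $\oD$, properness amounts to the single boundary equation
\begin{align}\label{eq:main}
|F_{1}|^{2}+\cdots+|F_{N}|^{2}=1\quad\text{on }\pD.
\end{align}
A holomorphic map $f$ with $|f|<1$ on $\oD$ may be viewed as a strict subsolution of \eqref{eq:main}.

Regular solutions of \eqref{eq:main} on $D=\BB^{n}$ are scarce. Alexander \cite{A1977} proved that the proper holomorphic self-maps of $\BB^{n}$ are automorphisms. For $N=n+1$ and maps of class $C^{3}$ up to the boundary, Webster \cite{W1979} showed that the linear embedding is the only solution modulo automorphisms when $n\geq3$, and Faran \cite{Fa1982} found exactly four solutions, all polynomial, when $n=2$. Cima and Suffridge \cite{CS1983} lowered the assumption to $C^{2}$. Huang \cite{H1999} extended the linearity theorem for $C^{2}$ maps to $N\leq2n-2$, and Forstneri\v{c} \cite{F1989} proved that $C^{N-n+1}$ solutions are rational in every codimension. More recently, rigidity was obtained in \cite{HPSSWZ2026} for maps which have many symmetries and are H\"older continuous with an exponent greater than $1/2$.

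Continuous solutions, by contrast, are plentiful. Using sums of peak functions of the kind that appeared in the work on inner functions \cite{HS1982}, L{\o}w \cite{L1985} and Forstneri\v{c} \cite{F1986} embedded strictly pseudoconvex domains properly into balls of high dimension, and L{\o}w's maps extend continuously to the boundary. Dor \cite{D1990} and Hakim \cite{Ha1990} then reached the optimal dimension $N=n+1$ with maps that are continuous on $\oD$. Other targets were treated in \cite{D1993,DF2010}. Thus, in codimension one, rigidity in $C^{2}$ coexists with flexibility in $C^{0}$, and one may ask which of the following alternatives holds:

$(i)$ every H\"older continuous proper holomorphic map $\BB^{n}\to\BB^{n+1}$ is rational;

$(ii)$ the flexibility of Dor and Hakim survives in $C^{\alpha}$ for some $\alpha>0$.

The closest earlier result is due to Stens{\o}nes \cite{S1996}. For each $\alpha<1/6$ she constructed a proper holomorphic map $\BB^{n}\to\BB^{N}$ of class $C^{\alpha}$ that does not extend holomorphically across the boundary, where $N=N(\alpha,n)$ is large. To our knowledge, the question has remained open in codimension one, for every $n\geq2$ and every $\alpha>0$. It has a well-known counterpart in Riemannian geometry, where the $C^{1}$ isometric hypersurfaces of Nash \cite{N1954} and Kuiper \cite{K1955} were upgraded to $C^{1,\theta}$ by Borisov \cite{B2004} and by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS2012}.

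We prove that $(ii)$ holds, on all strictly pseudoconvex domains and with an exponent that depends only on the dimension. Throughout the paper, $n\geq2$ and $D\subset\CC^{n}$ is a bounded strictly pseudoconvex domain with $C^{\infty}$ boundary. We write $\cA(D,\CC^{N})$ for the space of maps to $\CC^{N}$ that are holomorphic in $D$ and Lipschitz on $\oD$.

\begin{theorem}\label{Main01}
There is $\alpha_{n}\in(0,1/4]$, depending only on $n$, with the following property. Let $N\geq n+1$ and $0<\alpha\leq\alpha_{n}$, and let $f\in\cA(D,\CC^{N})$ satisfy $|f|<1$ on $\oD$. For every compact set $K\subset D$ and every $\varepsilon>0$, there is a proper holomorphic map $F:D\to\BB^{N}$ of class $C^{\alpha}(\oD)$ such that
\begin{align}\label{eq:concl}
\|F-f\|_{C^{0}(K)}<\varepsilon,\qquad\limsup_{D\ni z\to\zeta}\frac{|F(z)-F(\zeta)|}{|z-\zeta|^{\alpha}}>0\quad\text{for every }\zeta\in\pD.
\end{align}
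\end{theorem}

\begin{remark}
By Alexander's theorem, the condition $N\geq n+1$ cannot be weakened. The second property in \eqref{eq:concl} shows that $F$ has no H\"older exponent better than $\alpha$ at any boundary point. In particular, $F$ extends holomorphically across no point of $\pD$ and is not rational. Maps between balls obtained from different values of $\alpha$ are inequivalent under automorphisms.
\end{remark}

\begin{remark}
The number $\alpha_{n}$ given by the proof is very small, and we do not determine the optimal exponent. Compared with \cite{S1996}, the gain lies in the codimension and in the generality of the domains, not in the size of the exponent.
\end{remark}

Theorem \ref{Main01} is a special case of the following solvability result for a nonlinear boundary problem. Here $\nabla^{2}\rho$ denotes the real Hessian.

\begin{theorem}\label{Main02}
Let $N\geq n+1$ and $0<\alpha\leq\alpha_{n}$. Let $\varphi:\pD\to\mathbb{R}$ be Lipschitz, and let $\rho\in C^{2}(\CC^{N},\mathbb{R})$ satisfy
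\begin{align}\label{eq:convex}
|v|^{2}\leq\nabla^{2}\rho(y)(v,v)\leq4|v|^{2},\quad y,v\in\CC^{N}.
\end{align}
Suppose that $f\in\cA(D,\CC^{N})$ and $\rho(f)<\varphi$ on $\pD$. For every compact set $K\subset D$ and every $\varepsilon>0$, there is $F\in C^{\alpha}(\oD,\CC^{N})$, holomorphic in $D$, which satisfies \eqref{eq:concl} and
\begin{align}\label{eq:concl2}
\rho(F)=\varphi\;\text{ on }\pD,\qquad\|F-f\|_{C^{0}(\oD)}\leq C(n)\|\varphi-\rho(f)\|_{C^{0}(\pD)}^{1/2}.
\end{align}
\end{theorem}

For maps between balls we also obtain the exact rate at which the image approaches the sphere.

\begin{corollary}\label{cor01}
Let $N\geq n+1$ and $0<\alpha\leq\alpha_{n}$. Every holomorphic map $\BB^{n}\to\BB^{N}$ is a locally uniform limit of non-rational proper holomorphic maps $F:\BB^{n}\to\BB^{N}$ of class $C^{\alpha}(\overline{\BB^{n}})$, each of which satisfies, for some constant $C_{F}$,
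\begin{align}\label{eq:rate}
C_{F}^{-1}(1-|z|)^{2\alpha}\leq1-|F(z)|^{2}\leq C_{F}(1-|z|)^{2\alpha},\quad z\in\BB^{n}.
\end{align}
\end{corollary}

The next two consequences are H\"older versions of results of Dor \cite{D1993} and L{\o}w \cite{L1985}, respectively.

\begin{corollary}\label{cor02}
Let $\Omega\subset\CC^{N}$, $N\geq n+1$, be any bounded domain with $C^{2}$ boundary. Then there is a proper holomorphic map $D\to\Omega$ of class $C^{\alpha_{n}}(\oD)$.
\end{corollary}

\begin{corollary}\label{cor03}
Every positive Lipschitz function on $\pD$ has the form $|F_{1}|^{2}+\cdots+|F_{n+1}|^{2}$ with $F_{j}\in C^{\alpha_{n}}(\oD)$ holomorphic in $D$. Moreover, there is a proper holomorphic embedding $D\to\BB^{2n+1}$ which extends to an injective $C^{\alpha_{n}}$ map on $\oD$.
\end{corollary}

As in \cite{L1985,F1986,D1990,Ha1990,S1996}, we reduce the deficit $1-|F|^{2}$ by adding peak functions multiplied by vectors orthogonal to $F$. To get a H\"older continuous limit, as in the stages of \cite{CDS2012}, the deficit should drop by a fixed factor on the whole boundary whenever the frequency $\lambda$ grows by a fixed factor. Two difficulties arise. The first is that an exponential peak function oscillates at frequency $\lambda$ but is spread over a Euclidean ball of radius $\lambda^{-1/2}$. Freezing the previous map on such a ball forces the frequency to be roughly squared at each step. We use instead peak functions with polynomial decay, which are concentrated on nonisotropic balls.

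The second difficulty is that only $n$ complex directions are orthogonal to $F$, so overlapping peaks cannot all receive mutually orthogonal vectors. Nevertheless, their sum has to be bounded away from zero uniformly in $\lambda$. We choose the vectors at random. Since $\dim_{\mathbb{R}}\pD=2n-1<2n$, the sum is unlikely to be small somewhere on a given nonisotropic ball, and the Lov\'asz local lemma \cite{EL1975} excludes all these events at once. The resulting Lemma \ref{lem:key} is a relative of Donaldson's uniform transversality theorem \cite{Do1996}. The local lemma has served a similar purpose for metric embeddings in \cite{NN2012,T2021}.

Section \ref{SEC02} contains the geometric estimates, the peak functions and the probabilistic lemma. In Section \ref{SEC03} we establish the iterative Proposition \ref{pro01} and deduce Theorems \ref{Main01} and \ref{Main02}. The corollaries are proved in Section \ref{SEC04}.

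\section{Preliminaries}\label{SEC02}

\subsection{Notation and nonisotropic estimates}
The letters $C,c$ stand for positive constants that depend only on $n$ and may change between occurrences. Constants that may also depend on $D$ are written $C_{D},c_{D}$, and the same dependence is allowed in $O(\cdot)$. The threshold $\lambda_{D}$ below will be enlarged finitely many times.

Fix a smooth defining function $r$ of $D$ which is strictly plurisubharmonic near $\oD$. With subscripts on $r$ denoting complex derivatives, put
\begin{align*}
|v|_{\zeta}^{2}&=\sum_{j,k}r_{j\bar{k}}(\zeta)v_{j}\bar{v}_{k},\\
p(z,\zeta)&=-2\sum_{j}r_{j}(\zeta)(z_{j}-\zeta_{j})-\sum_{j,k}r_{jk}(\zeta)(z_{j}-\zeta_{j})(z_{k}-\zeta_{k}).
\end{align*}
Measuring lengths in the Levi norm $|\cdot|_{\zeta}$ is what will make $\alpha_{n}$ independent of $D$.

\begin{lemma}\label{lem:geo}
There are $\ell,t_{1}>0$ and a finite measure $\mu$ on $\pD$ with the following properties. If $\xi,\zeta\in\pD$ and $z\in\CC^{n}$ have mutual distances at most $2\ell$, then
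\begin{gather}
\Re p(z,\zeta)\geq-r(z)+\tfrac{3}{4}|z-\zeta|_{\zeta}^{2},\label{eq:G1}\\
|p(z,\zeta)-p(z,\xi)-p(\xi,\zeta)|\leq3|z-\xi|_{\xi}|\xi-\zeta|_{\zeta}.\label{eq:G2}
\end{gather}
For $\xi\in\pD$, $0<t\leq t_{1}$ and $0<\theta\leq1$, the sets
\begin{align*}
B_{\theta}(\xi,t)=\big\{y\in\pD:|p(y,\xi)|\leq\theta t,\;|y-\xi|_{\xi}\leq2\theta\sqrt{t}\big\}
\end{align*}
satisfy
\begin{align}\label{eq:G3}
\mu(B_{\theta}(\xi,t))\geq c\,\theta^{2n-1}t^{n},\qquad\mu(B_{1}(\xi,t))\leq Ct^{n}.
\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:G1} follows from the Taylor expansion
\begin{align}\label{eq:taylor}
r(z)=-\Re p(z,\zeta)+|z-\zeta|_{\zeta}^{2}+O(|z-\zeta|^{3}).
\end{align}
Since $p(\xi,\xi)=0$, the expression inside the modulus in \eqref{eq:G2} equals
\begin{align*}
\int_{0}^{1}\!\!\int_{0}^{1}\partial_{s}\partial_{t}\,p\big(\xi+s(z-\xi),\xi+t(\zeta-\xi)\big)\,ds\,dt.
\end{align*}
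At $(\xi,\xi)$, the mixed derivative of $p$ in the directions $v$ and $v'$ is $-2\sum r_{j\bar{k}}(\xi)v_{j}\overline{v'_{k}}$, because the terms containing $r_{jk}$ cancel. Its modulus is at most $2|v|_{\xi}|v'|_{\xi}$. Hence \eqref{eq:G2} holds for small $\ell$ by uniform continuity.

Let $H_{\xi}$ be the complex tangent space of $\pD$ at $\xi$, and let $\pi_{\xi}$ be the $|\cdot|_{\xi}$-orthogonal projection onto it. The map
\begin{align*}
y\longmapsto(v,x)=\big(\pi_{\xi}(y-\xi),\Im p(y,\xi)\big)\in H_{\xi}\times\mathbb{R}
\end{align*}
is a chart of $\pD$ near $\xi$, with size and bounds uniform in $\xi$, and $y-\xi=v+O(|x|+|v|^{2})$. Let $t$ be small. If $|v|_{\xi}\leq\theta\sqrt{t}/4$ and $|x|\leq\theta t/2$, then $|y-\xi|_{\xi}\leq\theta\sqrt{t}/2$. By \eqref{eq:taylor} we then have $|\Re p(y,\xi)|\leq\theta t/2$, so $y\in B_{\theta}(\xi,t)$. Conversely, $|v|_{\xi}\leq2\sqrt{t}$ and $|x|\leq t$ on $B_{1}(\xi,t)$. With respect to the Lebesgue measure of $(H_{\xi},|\cdot|_{\xi})\times\mathbb{R}$, the surface measure $\sigma$ has density $J(\xi)(1+O(|y-\xi|))$, where $J$ is a smooth positive function on $\pD$. Thus $\mu=J^{-1}\sigma$ satisfies \eqref{eq:G3} if $t_{1}$ is small.
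\end{proof}

Take $t_{0}\in(0,t_{1}]$ so small that $|v|_{\zeta}\leq2\sqrt{t_{0}}$ implies $|v|<\ell/4$ for all $\zeta\in\pD$. One more smallness condition on $t_{0}$ will appear in Lemma \ref{lem:peak}. For $z\in\oD$ and $\zeta\in\pD$, define
\begin{align*}
d(z,\zeta)=
\begin{cases}
\min\{|p(z,\zeta)|,t_{0}\},&|z-\zeta|\leq2\ell,\\
t_{0},&|z-\zeta|>2\ell,
\end{cases}
\qquad t(z)=\min\{|r(z)|,t_{0}\}.
\end{align*}
By \eqref{eq:G1},
\begin{align}\label{eq:d1}
d(z,\zeta)<t_{0}\quad\Longrightarrow\quad|z-\zeta|_{\zeta}^{2}\leq\tfrac{4}{3}d(z,\zeta)\;\text{ and }\;|z-\zeta|<\ell/4.
\end{align}
In particular, $B_{1}(\xi,t)=\{y\in\pD:d(y,\xi)\leq t\}$ for $t<t_{0}$. We also have
\begin{align}\label{eq:d2}
d(z,\zeta)\geq t(z),\qquad c_{D}|z-\zeta|^{2}\leq d(z,\zeta)\leq C_{D}|z-\zeta|,
\end{align}
and, for all $z\in\oD$ and $\xi,\zeta\in\pD$,
\begin{align}\label{eq:tri}
d(z,\zeta)\leq C\big(d(z,\xi)+d(\xi,\zeta)\big),\qquad d(\xi,\zeta)\leq C\big(d(z,\xi)+d(z,\zeta)\big).
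\end{align}
Indeed, each inequality in \eqref{eq:tri} is trivial if a term on its right side equals $t_{0}$. Otherwise \eqref{eq:G2} applies, its right side is at most $4|p(z,\xi)|^{1/2}|p(\xi,\zeta)|^{1/2}$ by \eqref{eq:G1}, and Young's inequality gives the claim. Taking $z=\zeta$ in the second inequality yields $d(\xi,\zeta)\leq Cd(\zeta,\xi)$.

For a scalar or vector-valued function $u$ on $\oD$, set
\begin{align*}
[u]=\sup\bigg\{\frac{|u(z)-u(\xi)|}{d(z,\xi)^{1/2}}:z\in\oD,\;\xi\in\pD,\;z\neq\xi\bigg\}.
\end{align*}
If $u$ is defined only on $\pD$, we restrict $z$ to $\pD$. By \eqref{eq:d2}, this seminorm is finite for Lipschitz functions.

\subsection{Peak functions}
Let $M=2n+3$. For a frequency $\lambda>1/t_{0}$, write $\omega(z,\zeta)=1+\lambda d(z,\zeta)$. By \eqref{eq:tri},
\begin{align}\label{eq:comp}
C^{-1}\omega(\xi,\zeta)\leq\omega(z,\zeta)\leq C\omega(\xi,\zeta)\quad\text{if }\lambda d(z,\xi)\leq1.
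\end{align}

\begin{lemma}\label{lem:peak}
If $t_{0}$ is small enough, then for all $\zeta\in\pD$ and $\lambda>1/t_{0}$ there is a function $P=P_{\zeta,\lambda}$, holomorphic near $\oD$, such that for $z\in\oD$,
\begin{gather}
|P(z)|\leq C\omega(z,\zeta)^{-M},\qquad|\nabla P(z)|\leq C_{D}\lambda\,\omega(z,\zeta)^{-M},\label{eq:P1}\\
|P(z)|\geq\tfrac{1}{2}\omega(z,\zeta)^{-M}\quad\text{if }d(z,\zeta)<t_{0}.\label{eq:P2}
\end{gather}
Moreover, if $\xi\in\pD$ and $\lambda d(z,\xi)\leq1$, then
\begin{align}
|P(z)-P(\xi)|&\leq C\big(\lambda d(z,\xi)+\lambda^{1/2}|z-\xi|_{\xi}\big)\omega(\xi,\zeta)^{-M}\label{eq:P3}\\
&\leq C(\lambda d(z,\xi))^{1/2}\omega(\xi,\zeta)^{-M}.\label{eq:P4}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi:\CC^{n}\to[0,1]$ be smooth, equal to $1$ on $\{|v|\leq\ell\}$ and supported in $\{|v|<2\ell\}$. Choose $\varepsilon_{0}>0$ small, so that $D'=\{r<\varepsilon_{0}\}$ is a bounded pseudoconvex neighborhood of $\oD$ and, by \eqref{eq:G1}, $\Re p(z,\zeta)\geq c_{D}$ for $z\in D'$ with $\ell/4\leq|z-\zeta|\leq2\ell$. Put
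\begin{align*}
\widetilde{P}(z)=\chi(z-\zeta)(1+\lambda p(z,\zeta))^{-M}.
\end{align*}
The form $(1+\lambda p(\cdot,\zeta))^{-M}\bar{\partial}\chi(\cdot-\zeta)$, extended by zero, is smooth and $\bar{\partial}$-closed on $D'$. It is $O(\lambda^{-M})$ together with each of its derivatives. H\"ormander's theorem \cite{Ho1965} says that on a bounded pseudoconvex domain every $\bar{\partial}$-closed $(0,1)$-form in $L^{2}$ equals $\bar{\partial}g$, with $\|g\|_{L^{2}}$ at most a constant times the $L^{2}$ norm of the form. By interior elliptic estimates, the solution $g$ for our form is $O(\lambda^{-M})$ in $C^{1}$ on a fixed neighborhood of $\oD$. The function $P=\widetilde{P}-g$ is holomorphic near $\oD$.

There is $C_{0}$, depending on $D$ but not on $t_{0}$, $\zeta$ or $\lambda$, such that $C_{0}\lambda^{-M}$ bounds $|g|$ on $\oD$, the Lipschitz constant of $g$ on $\oD$, and that of $\widetilde{P}$ on $\oD\cap\{|z-\zeta|\geq\ell/4\}$. Here the Lipschitz constants may be taken in any of the norms $|\cdot|_{\xi}$. We now fix $t_{0}$ so that $C_{0}(2t_{0})^{M}\leq1/2$. Since $\omega\leq2\lambda t_{0}$, this gives
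\begin{align}\label{eq:absorb}
C_{0}\lambda^{-M}\leq\tfrac{1}{2}\omega^{-M}\quad\text{on }\oD\times\pD.
\end{align}
For $z\in\oD$ with $|z-\zeta|\leq2\ell$ we have $\Re p\geq0$, and so $(1+\lambda|p|)/\sqrt{2}\leq|1+\lambda p|\leq1+\lambda|p|$. Together with \eqref{eq:d1} and \eqref{eq:absorb}, this proves \eqref{eq:P1} and \eqref{eq:P2}.

Now let $\lambda d(z,\xi)\leq1$, so that $|z-\xi|<\ell/4$. If $|\xi-\zeta|>\ell/2$, then \eqref{eq:P3} follows from the Lipschitz bounds and \eqref{eq:absorb}. If $|\xi-\zeta|\leq\ell/2$, the contribution of $g$ is handled in the same way, and $\widetilde{P}(z)-\widetilde{P}(\xi)$ equals
\begin{align*}
X^{-M}-Y^{-M}=\frac{Y-X}{Y}\sum_{i=1}^{M}X^{-i}Y^{i-M},\quad X=1+\lambda p(z,\zeta),\;Y=1+\lambda p(\xi,\zeta).
\end{align*}
By \eqref{eq:comp}, the sum has modulus at most $C\omega(\xi,\zeta)^{-M}$. By \eqref{eq:G1} and \eqref{eq:G2},
\begin{align*}
|X-Y|\leq\lambda d(z,\xi)+C\lambda^{1/2}|z-\xi|_{\xi}|Y|^{1/2}.
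\end{align*}
As $|Y|\geq1$, we obtain \eqref{eq:P3}. Finally, \eqref{eq:P4} follows from \eqref{eq:d1}.
\end{proof}

Given $\lambda$, select points $\zeta_{1},\zeta_{2},\ldots\in\pD$ one at a time, subject to $\lambda d(\zeta_{i},\zeta_{j})\geq1$ for all $j<i$, for as long as possible. The process stops by \eqref{eq:d2}, and then the cells
\begin{align*}
Q_{j}=\{\xi\in\pD:\lambda d(\xi,\zeta_{j})\leq1\}
\end{align*}
cover $\pD$. Write $P_{j}=P_{\zeta_{j},\lambda}$.

\begin{lemma}\label{lem:sum}
There is $\lambda_{D}>1/t_{0}$ such that for $\lambda\geq\lambda_{D}$,
\begin{align}\label{eq:S1}
\sum_{j}\omega(z,\zeta_{j})^{-n-1}\leq C,\quad z\in\oD.
\end{align}
If $v_{j}\in\CC^{N}$ and $|v_{j}|\leq A$, then $w=\sum_{j}P_{j}v_{j}$ satisfies, for $z\in\oD$,
\begin{align}\label{eq:S2}
|w(z)|\leq\frac{CA}{1+\lambda t(z)},\qquad|\nabla w(z)|\leq C_{D}A\lambda,\qquad[w]\leq CA\lambda^{1/2}.
\end{align}
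\end{lemma}

\begin{proof}
By \eqref{eq:tri}, the sets $B_{1}(\zeta_{j},c/\lambda)$ are pairwise disjoint for small $c$. By \eqref{eq:G3}, each has measure at least $c\lambda^{-n}$, so there are at most $C_{D}\lambda^{n}$ indices. Let $1\leq R\leq c\lambda t_{0}$ and $I=\{j:\lambda d(z,\zeta_{j})\leq R\}$. If $i\in I$, then \eqref{eq:tri} places all the above sets with $j\in I$ inside $B_{1}(\zeta_{i},CR/\lambda)$. Hence $\#I\leq CR^{n}$. Summing over dyadic $R$, we bound the left side of \eqref{eq:S1} by $C+C_{D}\lambda^{n}(\lambda t_{0})^{-n-1}$, which is at most $C+1$ for large $\lambda$.

The first two bounds in \eqref{eq:S2} follow from \eqref{eq:d2}, \eqref{eq:P1} and \eqref{eq:S1}. For the third, use \eqref{eq:P4} when $\lambda d(z,\xi)\leq1$, and $|w|\leq CA$ otherwise.
\end{proof}

\subsection{Sums of peak functions without boundary zeros}
We use the Lov\'asz local lemma \cite{EL1975} in the form of \cite[Corollary 5.1.2]{AS2016}. Suppose that each of finitely many events has probability at most $p_{0}$ and is mutually independent of all but at most $m$ of the others. If $ep_{0}(m+1)\leq1$, then with positive probability none of the events occurs.

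\begin{lemma}\label{lem:key}
There is $\eta=\eta(n)\in(0,1/2]$ such that the following holds for $\lambda\geq\lambda_{D}$. For arbitrary complex subspaces $E_{j}\subset\CC^{N}$ of dimension $n$, there are $u_{j}\in E_{j}$ with $|u_{j}|\leq1$ such that $U=\sum_{j}P_{j}u_{j}$ satisfies
\begin{align*}
\eta\leq|U|\leq\tfrac{1}{2}\quad\text{on }\pD.
\end{align*}
\end{lemma}

\begin{remark}
No relation between the spaces $E_{j}$ is assumed, so no frame orthogonal to $F$ will be needed. The proof uses the boxes $B_{\theta}(\xi,1/\lambda)$, whose relative measure in a cell is at least of order $\theta^{2n-1}$. The balls $B_{1}(\xi,\theta^{2}/\lambda)$ have relative measure of order $\theta^{2n}$ and would require $\dim E_{j}>n$.
\end{remark}

\begin{proof}
Let the $u_{j}$ be independent, with $u_{j}$ uniformly distributed in the unit ball of $E_{j}$. For $R\geq1$ to be chosen, put
\begin{align*}
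\theta=R^{-n-2},\qquad I_{j}=\{i:\lambda d(\zeta_{j},\zeta_{i})\leq R\},\qquad U_{j}=\sum_{i\in I_{j}}P_{i}u_{i}.
\end{align*}
Since $M=(n+1)+(n+2)$, we deduce from \eqref{eq:comp}, \eqref{eq:P1} and \eqref{eq:S1} that
\begin{align}\label{eq:tail}
|U-U_{j}|\leq C\sum_{i\notin I_{j}}\omega(\zeta_{j},\zeta_{i})^{-M}\leq C_{1}\theta\quad\text{on }Q_{j},
\end{align}
where $C_{1}=C_{1}(n)$. Let $\mathcal{B}_{j}$ be the event that $\min_{Q_{j}}|U_{j}|\leq2C_{1}\theta$.

{\bf Step 1.} We claim that $\mathbb{P}(\mathcal{B}_{j})\leq C\theta$. Suppose that $|U_{j}(\xi)|\leq2C_{1}\theta$ at some $\xi\in Q_{j}$. For $y\in B_{\theta}(\xi,1/\lambda)$ we have $\lambda d(y,\xi)\leq\theta$ and $\lambda^{1/2}|y-\xi|_{\xi}\leq2\theta$. Thus \eqref{eq:P3} and \eqref{eq:S1} give $|U_{j}(y)|\leq C_{2}\theta$ with $C_{2}=C_{2}(n)$. By \eqref{eq:tri}, this box lies in $Q_{j}^{\ast}=B_{1}(\zeta_{j},C_{3}/\lambda)$, where $C_{3}=C_{3}(n)$, and we may assume that $C_{3}/\lambda_{D}<t_{0}$. Therefore, by \eqref{eq:G3}, the event $\mathcal{B}_{j}$ implies
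\begin{align}\label{eq:badmeas}
\mu\big(\{y\in Q_{j}^{\ast}:|U_{j}(y)|\leq C_{2}\theta\}\big)\geq c\,\theta^{2n-1}\lambda^{-n}.
\end{align}
Now fix $y\in Q_{j}^{\ast}$ and condition on all $u_{i}$ with $i\neq j$. We have $j\in I_{j}$, and $|P_{j}(y)|\geq c$ by \eqref{eq:P2}. So the inequality $|U_{j}(y)|\leq C_{2}\theta$ confines $u_{j}$ to a ball of radius $C\theta$ in $E_{j}\cong\mathbb{R}^{2n}$, and has probability at most $C\theta^{2n}$. By Fubini's theorem and \eqref{eq:G3}, the left side of \eqref{eq:badmeas} has expectation at most $C\theta^{2n}\lambda^{-n}$. Markov's inequality proves the claim.

{\bf Step 2.} The event $\mathcal{B}_{j}$ is mutually independent of all $\mathcal{B}_{k}$ with $I_{k}\cap I_{j}=\emptyset$. Every other index $k$ satisfies $\omega(\zeta_{j},\zeta_{k})\leq CR$ by \eqref{eq:tri}, and there are at most $CR^{n+1}$ such indices by \eqref{eq:S1}. As $\theta R^{n+1}=R^{-1}$, the local lemma applies when $R=R(n)$ is large. Hence there is a choice of the $u_{j}$ for which no $\mathcal{B}_{j}$ occurs. For this choice, \eqref{eq:S2} and \eqref{eq:tail} give $C_{1}\theta\leq|U|\leq C$ on $\pD$. It remains to multiply all $u_{j}$ by a small constant depending only on $n$.
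\end{proof}

\section{The proof of Theorems \ref{Main01} and \ref{Main02}}\label{SEC03}

Let $N,\rho,\varphi$ be as in Theorem \ref{Main02}. With $\eta$ from Lemma \ref{lem:key}, set
\begin{align}\label{eq:par1}
\kappa=\frac{\eta^{2}}{8},\qquad\tau=1-\kappa,\qquad c_{\ast}=\frac{\eta\sqrt{\kappa}}{2},\qquad\alpha_{n}=\frac{\log(1/\tau)}{2\log b_{\ast}}.
\end{align}
Here $b_{\ast}\geq4$ is a large constant. It will be subject to finitely many lower bounds, all depending only on $n$, and the constants $C$ do not depend on it. Note that $\alpha_{n}\leq1/4$. For $0<\alpha\leq\alpha_{n}$, $\delta_{0}>0$ and $\lambda_{0}\geq\lambda_{D}$, define
\begin{align}\label{eq:par2}
b=\tau^{-1/(2\alpha)}\geq b_{\ast},\qquad\delta_{q}=\delta_{0}\tau^{q},\qquad\lambda_{q}=\lambda_{0}b^{q},\qquad q\geq0.
\end{align}
Then $\delta_{q}^{1/2}\lambda_{q}^{\alpha}$ is independent of $q$. The solution will be the limit of a sequence of strict subsolutions produced by the next proposition.

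\begin{prop}\label{pro01}
There is $L=L(n)\geq1$ such that the following holds if $b_{\ast}$ is large enough. Suppose that $F_{q}\in\cA(D,\CC^{N})$ and that its deficit $h_{q}=\varphi-\rho(F_{q})$ on $\pD$ satisfies
\begin{align}\label{eq:ind}
\delta_{q}\leq h_{q}\leq2\delta_{q},\qquad[F_{q}]\leq L\delta_{q}^{1/2}\lambda_{q}^{1/2},\qquad[h_{q}]\leq L\delta_{q}\lambda_{q}^{1/2}.
\end{align}
Then there is $F_{q+1}=F_{q}+w_{q+1}\in\cA(D,\CC^{N})$ which satisfies \eqref{eq:ind} with $q+1$ in place of $q$, and
\begin{gather}
|w_{q+1}(z)|\leq\frac{C\delta_{q}^{1/2}}{1+\lambda_{q+1}t(z)},\quad|\nabla w_{q+1}(z)|\leq C_{D}\delta_{q}^{1/2}\lambda_{q+1},\quad z\in\oD,\label{eq:inc1}\\
|w_{q+1}|\geq c_{\ast}\delta_{q}^{1/2}\quad\text{on }\pD.\label{eq:inc2}
\end{gather}
\end{prop}

\begin{remark}
The bound on $[h_{q}]$ is smaller, by a factor of order $\delta_{q}^{1/2}$, than the one that the chain rule would give. It has to be carried through the iteration because the next amplitude is built from the square root of the deficit.
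\end{remark}

\subsection{Construction of the perturbation}
Write $\rho'(y)v$ for the real differential of $\rho$ at $y$ applied to $v$. By \eqref{eq:convex}, the map $\rho'$ is $4$-Lipschitz, and
\begin{align}\label{eq:quad}
\tfrac{1}{2}|v|^{2}\leq\rho(y+v)-\rho(y)-\rho'(y)v\leq2|v|^{2}.
\end{align}
The following lemma serves both for Proposition \ref{pro01} and for the initial map.

\begin{lemma}\label{lem:step}
Let $F\in\cA(D,\CC^{N})$, let $a:\pD\to[0,A]$ satisfy $[a]<\infty$, and let $\lambda\geq\lambda_{D}$. Then there is $w\in\cA(D,\CC^{N})$ satisfying \eqref{eq:S2} such that, with $G=(\rho(F+w)-\rho(F))|_{\pD}$, we have on $\pD$
\begin{gather}
|w|\geq\eta a-C[a]\lambda^{-1/2},\label{eq:T1}\\
\tfrac{1}{2}\eta^{2}a^{2}-\mathcal{E}\leq G\leq\tfrac{1}{2}a^{2}+\mathcal{E},\qquad\mathcal{E}:=CA([a]+[F])\lambda^{-1/2},\label{eq:T2}\\
[G]\leq CA\big([F]+A\lambda^{1/2}\big).\label{eq:T3}
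\end{gather}
\end{lemma}

\begin{proof}
The kernel of the real linear form $\rho'(F(\zeta_{j}))$ contains a complex subspace of dimension $N-1\geq n$. Choose an $n$-dimensional complex subspace $E_{j}$ of this kernel. Take $u_{j}$ and $U$ from Lemma \ref{lem:key}, and define
\begin{align*}
w=\sum_{j}P_{j}v_{j},\qquad v_{j}=a(\zeta_{j})u_{j}.
\end{align*}
Then \eqref{eq:S2} holds. For $\xi\in\pD$, estimates \eqref{eq:P1} and \eqref{eq:S1} give
\begin{align*}
|w(\xi)-a(\xi)U(\xi)|\leq[a]\sum_{j}d(\xi,\zeta_{j})^{1/2}|P_{j}(\xi)|\leq C[a]\lambda^{-1/2}.
\end{align*}
This proves \eqref{eq:T1}, and also
\begin{align}\label{eq:sq}
\big||w|^{2}-a^{2}|U|^{2}\big|\leq CA[a]\lambda^{-1/2}\quad\text{on }\pD.
\end{align}
For any complex numbers $\gamma_{j}$ we have $\rho'(F(\zeta_{j}))(\gamma_{j}v_{j})=0$. Therefore
\begin{align}\label{eq:lin}
\Big|\rho'(F(\xi))\sum_{j}\gamma_{j}v_{j}\Big|&\leq4A\sum_{j}|\gamma_{j}||F(\xi)-F(\zeta_{j})|\notag\\
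&\leq4A[F]\lambda^{-1/2}\sum_{j}|\gamma_{j}|\,\omega(\xi,\zeta_{j})^{1/2}.
\end{align}
Taking $\gamma_{j}=P_{j}(\xi)$, we obtain
\begin{align}\label{eq:lin2}
|\rho'(F)w|\leq CA[F]\lambda^{-1/2}\quad\text{on }\pD.
\end{align}
Now \eqref{eq:T2} follows from \eqref{eq:quad}, \eqref{eq:sq}, \eqref{eq:lin2} and $\eta\leq|U|\leq1/2$.

To prove \eqref{eq:T3}, let $z,\xi\in\pD$. If $\lambda d(z,\xi)\geq1$, it suffices to note that $|G|\leq CA^{2}+CA[F]\lambda^{-1/2}$, by \eqref{eq:quad} and \eqref{eq:lin2}. Suppose that $\lambda d(z,\xi)\leq1$. For fixed $v$, the function $y\mapsto\rho(y+v)-\rho(y)$ is $4|v|$-Lipschitz. Using this with $v=w(z)$, and then the Lipschitz bound on $\rho'$, we find
\begin{align*}
|G(z)-G(\xi)|&\leq CA|F(z)-F(\xi)|+\big|\rho(F(\xi)+w(z))-\rho(F(\xi)+w(\xi))\big|\\
&\leq CA|F(z)-F(\xi)|+CA|w(z)-w(\xi)|+\big|\rho'(F(\xi))(w(z)-w(\xi))\big|.
\end{align*}
By \eqref{eq:S2}, the first two terms are at most $CA([F]+A\lambda^{1/2})d(z,\xi)^{1/2}$. For the last one, apply \eqref{eq:lin} with $\gamma_{j}=P_{j}(z)-P_{j}(\xi)$. In view of \eqref{eq:P4} and \eqref{eq:S1}, it is at most $CA[F]d(z,\xi)^{1/2}$.
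\end{proof}

\begin{proof}[Proof of Proposition \ref{pro01}]
Apply Lemma \ref{lem:step} with
\begin{align*}
F=F_{q},\qquad a=(h_{q}-\delta_{q+1})^{1/2},\qquad A=(2\delta_{q})^{1/2},\qquad\lambda=\lambda_{q+1},
\end{align*}
and let $w_{q+1}=w$. This choice is admissible, since \eqref{eq:ind} gives
\begin{align*}
\kappa\delta_{q}\leq a^{2}\leq(1+\kappa)\delta_{q},\qquad[a]\leq\frac{[h_{q}]}{2(\kappa\delta_{q})^{1/2}}\leq CL\delta_{q}^{1/2}\lambda_{q}^{1/2}.
\end{align*}
The bounds \eqref{eq:inc1} are contained in \eqref{eq:S2}. Note that $h_{q+1}=h_{q}-G$ and $\delta_{q}\leq2\delta_{q+1}$. Hence \eqref{eq:S2} and \eqref{eq:T1}--\eqref{eq:T3} provide $C_{4}=C_{4}(n)\geq1$, independent of $L$ and $b$, such that
\begin{align}\label{eq:four}
\begin{cases}
\mathcal{E}\leq C_{4}Lb^{-1/2}\delta_{q},\\
|w_{q+1}|\geq(2c_{\ast}-C_{4}Lb^{-1/2})\delta_{q}^{1/2}\quad\text{on }\pD,\\
[F_{q+1}]\leq C_{4}(1+Lb^{-1/2})\delta_{q+1}^{1/2}\lambda_{q+1}^{1/2},\\
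[h_{q+1}]\leq C_{4}(1+Lb^{-1/2})\delta_{q+1}\lambda_{q+1}^{1/2}.
\end{cases}
\end{align}
Take $L=2C_{4}$ and require that
\begin{align*}
C_{4}Lb_{\ast}^{-1/2}\leq\min\{\kappa/2,c_{\ast}\}.
\end{align*}
Then \eqref{eq:four} yields \eqref{eq:inc2}, both seminorm bounds at level $q+1$, and $\mathcal{E}\leq\kappa\delta_{q}/2$. Finally, $h_{q+1}-\delta_{q+1}=a^{2}-G$, so by \eqref{eq:par1} and \eqref{eq:T2},
\begin{align*}
0\leq\frac{a^{2}}{2}-\mathcal{E}\leq h_{q+1}-\delta_{q+1}\leq(1-4\kappa)(1+\kappa)\delta_{q}+\frac{\kappa}{2}\delta_{q}\leq\delta_{q+1}.
\end{align*}
This is the remaining assertion of \eqref{eq:ind} at level $q+1$.
\end{proof}

\subsection{The proof of Theorem \ref{Main02}}
We first prepare a map satisfying \eqref{eq:ind} with $q=0$, then pass to the limit, and finally identify the H\"older exponent.

{\bf Step 1.} Put $H=\max_{\pD}(\varphi-\rho(f))$ and $\delta_{0}=\frac{1}{2}\min_{\pD}(\varphi-\rho(f))>0$. Starting from $f_{0}=f$, we construct maps $f_{k}\in\cA(D,\CC^{N})$ for which $g_{k}=\varphi-\rho(f_{k})-\delta_{0}$ satisfies
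\begin{align*}
0<g_{k}\leq(1-\eta^{2}/4)^{k}H\quad\text{on }\pD.
\end{align*}
Given $f_{k}$, apply Lemma \ref{lem:step} to $F=f_{k}$ and the Lipschitz function $a=g_{k}^{1/2}$, with $A=\max a$. Choose $\lambda$ so large that $\mathcal{E}\leq\frac{1}{4}\eta^{2}\min g_{k}$ and, by \eqref{eq:S2}, $|w|\leq2^{-k-2}\varepsilon$ on $K$. For $f_{k+1}=f_{k}+w$, inequality \eqref{eq:T2} gives
\begin{align*}
\tfrac{1}{4}g_{k}\leq g_{k+1}\leq(1-\eta^{2}/4)g_{k},
\end{align*}
as required. Moreover, $|w|\leq C(1-\eta^{2}/4)^{k/2}H^{1/2}$ on $\oD$. After finitely many steps we have $g_{k}\leq\delta_{0}$. Then $F_{0}=f_{k}$ satisfies
\begin{align}\label{eq:init}
\delta_{0}\leq h_{0}\leq2\delta_{0},\quad\|F_{0}-f\|_{C^{0}(K)}\leq\varepsilon/2,\quad\|F_{0}-f\|_{C^{0}(\oD)}\leq CH^{1/2}.
\end{align}
Since $[F_{0}]$ and $[h_{0}]$ are finite, \eqref{eq:ind} holds with $q=0$ for all sufficiently large $\lambda_{0}$.

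{\bf Step 2.} Apply Proposition \ref{pro01} repeatedly. By \eqref{eq:inc1}, the maps $F_{q}$ converge uniformly on $\oD$ to a map $F$, holomorphic in $D$, and
\begin{align*}
\|F-F_{0}\|_{C^{0}(\oD)}\leq C\delta_{0}^{1/2},\qquad\|F-F_{0}\|_{C^{0}(K)}\leq\frac{C\delta_{0}^{1/2}}{1+\lambda_{0}\min_{K}t}.
\end{align*}
Fix $\lambda_{0}$ so large that the last quantity is less than $\varepsilon/2$. As $h_{q}\to0$, these bounds and \eqref{eq:init} prove \eqref{eq:concl2} and the first part of \eqref{eq:concl}.

Since $D$ is smoothly bounded, its inner distance is comparable to the Euclidean one. Hence \eqref{eq:par2} and \eqref{eq:inc1} imply that for $z,z'\in\oD$,
\begin{align*}
\sum_{q\geq1}|w_{q}(z)-w_{q}(z')|\leq C'\sum_{q\geq1}\lambda_{q}^{-\alpha}\min\{1,\lambda_{q}|z-z'|\}\leq C''|z-z'|^{\alpha},
\end{align*}
with $C',C''$ independent of $z,z'$. The last inequality follows by splitting the sum into two geometric series at $\lambda_{q}|z-z'|=1$. As $F_{0}$ is Lipschitz, $F\in C^{\alpha}(\oD,\CC^{N})$.

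{\bf Step 3.} Let $\zeta\in\pD$ and $s_{q}=(\lambda_{q}\lambda_{q+1})^{-1/2}$. For $q\geq q_{0}$, with $q_{0}$ large and independent of $\zeta$, let $z_{q}$ be the point close to $\zeta$ on the inner normal at which $r(z_{q})=-s_{q}$. The linear part of $p(\cdot,\zeta)$ is real on this normal, so $p(z_{q},\zeta)=s_{q}+O(s_{q}^{2})$. We may thus assume that
\begin{align*}
t(z_{q})=s_{q},\qquad d(z_{q},\zeta)\leq2s_{q},\qquad|z_{q}-\zeta|\leq C_{D}s_{q}.
\end{align*}
Since $\lambda_{q}s_{q}=b^{-1/2}$ and $\lambda_{q+1}s_{q}=b^{1/2}$, we get from \eqref{eq:ind} and \eqref{eq:inc1} that
\begin{align*}
|F(z_{q})-F_{q}(\zeta)|\leq[F_{q}](2s_{q})^{1/2}+\sum_{k\geq q}\frac{C\delta_{k}^{1/2}}{\lambda_{k+1}s_{q}}\leq CLb^{-1/4}\delta_{q}^{1/2}\leq\frac{c_{\ast}}{4}\delta_{q}^{1/2}.
\end{align*}
The last inequality is our final requirement on $b_{\ast}$. Using this estimate for $q$ and $q+1$, together with \eqref{eq:inc2}, we obtain
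\begin{align}\label{eq:osc}
|F(z_{q+1})-F(z_{q})|\geq|w_{q+1}(\zeta)|-\frac{c_{\ast}}{2}\delta_{q}^{1/2}\geq\frac{c_{\ast}}{2}\delta_{q}^{1/2},\quad q\geq q_{0}.
\end{align}
So at least one point $z\in\{z_{q},z_{q+1}\}$ satisfies $|F(z)-F(\zeta)|\geq c_{\ast}\delta_{q}^{1/2}/4$, while $|z-\zeta|\leq C_{D}\lambda_{q}^{-1}$. Since $\delta_{q}^{1/2}\lambda_{q}^{\alpha}$ is a positive constant, the second part of \eqref{eq:concl} follows. \qed

\subsection{The proof of Theorem \ref{Main01}}
Apply Theorem \ref{Main02} with $\rho(y)=|y|^{2}$ and $\varphi=1$. Then $|F|=1$ on $\pD$, and $F$ is not constant by \eqref{eq:concl}. The maximum principle gives $|F|<1$ in $D$. As $F$ is continuous on $\oD$, it is a proper map from $D$ to $\BB^{N}$. \qed

\section{Further analysis for balls and for general targets}\label{SEC04}

On the ball, the oscillation bound \eqref{eq:osc} controls the distance from $F(z)$ to the target sphere from below, and the H\"older bound controls it from above.

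\begin{proof}[Proof of Corollary \ref{cor01}]
A holomorphic map $f:\BB^{n}\to\BB^{N}$ is the locally uniform limit of the maps $f(s\,\cdot)$ as $s\uparrow1$, and Theorem \ref{Main01} applies to each of these. It remains to verify \eqref{eq:rate} for the map $F$ constructed in Section \ref{SEC03}, where we take $r(z)=|z|^{2}-1$. Below, $C_{F}$ denotes constants independent of $\zeta$, $x$ and $q$.

Fix $\zeta\in\partial\BB^{n}$ and let $g(x)=F(x\zeta)$ on the closed unit disc. For $0\leq x<1$, let $\nu_{x}$ be the harmonic measure of the disc at $x$. Since $g$ is holomorphic and $|g|=1$ on the circle,
\begin{align}\label{eq:var}
1-|g(x)|^{2}=\int|g-g(x)|^{2}\,d\nu_{x}.
\end{align}
As $2\alpha<1$, the right side is at most
\begin{align*}
C_{F}(1-x^{2})\int_{-\pi}^{\pi}|e^{i\vartheta}-x|^{2\alpha-2}\,d\vartheta\leq C_{F}(1-x)^{2\alpha}.
\end{align*}
For the lower bound, write $z_{q}=x_{q}\zeta$, so that $1-x_{q}^{2}=s_{q}=bs_{q+1}$. Let $q\geq q_{0}$ and $x,x'\in[x_{q},x_{q+1}]$. Harnack's inequality gives $\nu_{x'}\leq C_{F}\nu_{x}$. By Jensen's inequality and \eqref{eq:var},
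\begin{align*}
|g(x')-g(x)|^{2}\leq\int|g-g(x)|^{2}\,d\nu_{x'}\leq C_{F}(1-|g(x)|^{2}).
\end{align*}
Taking $x'=x_{q}$ and $x'=x_{q+1}$ and using \eqref{eq:osc}, we obtain $\delta_{q}\leq C_{F}(1-|g(x)|^{2})$. Also $(1-x)^{2\alpha}\leq\lambda_{q}^{-2\alpha}\leq C_{F}\delta_{q}$. This proves the lower bound for $|z|\geq x_{q_{0}}$. On the remaining compact ball it holds because $|F|<1$ there.
\end{proof}

The uniform estimate in \eqref{eq:concl2} keeps the whole image close to that of the initial map. For a general target, it therefore suffices to work near one boundary point.

\begin{proof}[Proof of Corollary \ref{cor02}]
At a point of $\overline{\Omega}$ farthest from the origin, $\partial\Omega$ is strongly convex. Hence $\Omega$ has a strictly plurisubharmonic $C^{2}$ local defining function $\rho_{0}$ there. Use an affine change of coordinates to move this point to $0$ and to normalize the Levi form. Then
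\begin{align*}
\rho_{0}(y)=\Re\big(\beta(y)+Q(y)\big)+|y|^{2}+o(|y|^{2}),
\end{align*}
where $\beta\neq0$ is complex linear and $Q$ is a holomorphic quadratic form. Choose $v$ with $\beta(v)=1$ and take $y+Q(y)v$ as new local holomorphic coordinates. In these coordinates $\rho_{0}(y)=\Re\beta(y)+|y|^{2}+S(y)$, where $S$ is $C^{2}$ and its $2$-jet at $0$ vanishes.

Let $\psi$ be a smooth function equal to $1$ on $\{|y|\leq1\}$ and supported in $\{|y|<2\}$. The $C^{2}$ norm of $\psi(\cdot/s)S$ tends to zero with $s$. Thus, for small $s>0$, the function
\begin{align*}
\rho(y)=\Re\beta(y)+|y|^{2}+\psi(y/s)S(y)
\end{align*}
satisfies \eqref{eq:convex} on $\CC^{N}$ and agrees with $\rho_{0}$ on $\{|y|\leq s\}$.

Apply Theorem \ref{Main02} with $\alpha=\alpha_{n}$, $\varphi=0$ and a constant map $f=y_{0}$, where $\rho(y_{0})<0$. If $y_{0}$ is close enough to $0$, then \eqref{eq:concl2} gives $F(\oD)\subset\{|y|<s\}$. The function $\rho(F)$ is plurisubharmonic and vanishes on $\pD$. It is negative on $K$ if we take $K$ to be a point and $\varepsilon$ small, so it is negative throughout $D$. Returning to the original coordinates, we get a $C^{\alpha_{n}}$ map that sends $D$ holomorphically into $\Omega$ and $\pD$ into $\partial\Omega$. Such a map is proper.
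\end{proof}

\begin{proof}[Proof of Corollary \ref{cor03}]
The first assertion is Theorem \ref{Main02} with $N=n+1$, $\rho(y)=|y|^{2}$ and $f=0$. For the second, choose $s>0$ with $s|z|<1$ on $\oD$, and write $1-s^{2}|z|^{2}=|F(z)|^{2}$ on $\pD$ by the first assertion. Then $z\mapsto(sz,F(z))$ is an injective $C^{\alpha_{n}}$ map of $\oD$ into $\CC^{2n+1}$. It is a holomorphic immersion on $D$ and has norm one on $\pD$. By the maximum principle, it embeds $D$ properly into $\BB^{2n+1}$.
\end{proof}

\end{document}
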